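\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\title{On the growth of Steklov and Neumann eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By averaging a variational inequality over families of trial functions, we bound the Steklov and Neumann eigenvalues of a bounded Lipschitz set $\Omega\subset\R^n$ in terms of its volume alone.

If $\Omega$ has the volume of a ball of radius $R$, its Steklov eigenvalues obey the Weyl-type bound
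\[
\sigma_k(\Omega)\le \frac{720\,n}{R}\,(64k)^{\frac1{n-1}}
\]
for each $k\ge1$. This replaces the exponent $2/n$ of Colbois, El Soufi and Girouard by the optimal one. It also determines the optimal exponent when the perimeter is prescribed, which is $(n^2-2)/(n(n-1)^2)$.

We then extend the inequalities of Brock and Weinberger from the first positive eigenvalue to all of them. Each Steklov or Neumann eigenvalue of $\Omega$ is at most an absolute constant times the corresponding eigenvalue of the ball of equal volume, uniformly in both the index and the dimension.
\end{abstract}

\section{Introduction}

The size of a domain limits how high its free vibrations can be pitched. This is so whether the mass is spread through the interior, as in the Neumann problem, or sits on the boundary, as in the Steklov problem. (Throughout, $\Omega\subset\R^n$, $n\ge2$, is a nonempty bounded open set with Lipschitz boundary, not necessarily connected. For background we refer to the surveys \cite{GiPo,CGGS}.) Our subject is the largest value that the $k$-th eigenvalue can have when the volume is given. The tool is the averaged variational principle that Harrell and Stubbe \cite{HaSt} extracted from an argument of Kr\"oger \cite{Kro} and applied to graphs.

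For the Neumann problem, Kr\"oger's bound grows with $k$ at the rate of Weyl's law. For the Steklov problem the Weyl rate is $k^{1/(n-1)}$, whereas the general bound of Colbois, El Soufi and Girouard \cite{CEG} grows like $k^{2/n}$, which is faster when $n\ge3$. Provenzano and Stubbe \cite{PrSt} obtained the Weyl rate for $C^2$ domains, with constants that depend on the curvature of the boundary and on a tubular neighborhood of it. Girouard and Polterovich \cite[Open Problem 5]{GiPo} asked whether the Weyl rate holds uniformly among domains of given perimeter. Perforated domains show that it does not \cite{GHL,GKL}. To our knowledge the true rate has remained undetermined for $n\ge3$, both for given perimeter and for given volume; see \cite[\S4]{CGGS} for the known bounds.

We determine both rates in Section~2. In Section~3 we identify the supremum of every Steklov and Neumann eigenvalue, at given volume, up to a factor that depends neither on $k$ nor on $n$. Our constants are explicit but large, and we do not determine the best ones.

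Since eigenvalues are not numbered in the same way by all writers, we first fix our conventions.

\begin{definition}
The \emph{Steklov} and \emph{Neumann eigenvalues} of $\Omega$,
\[
0=\sigma_0\le\sigma_1\le\cdots\qquad\text{and}\qquad 0=\mu_0\le\mu_1\le\cdots,
\]
are the min-max values on $H^1(\Omega)$ of
\[
\frac{\int_\Omega|\nabla u|^2}{\int_{\partial\Omega}|u|^2}
\qquad\text{and}\qquad
\frac{\int_\Omega|\nabla u|^2}{\int_{\Omega}|u|^2},
\]
respectively. The unit ball is $B$, and $\omega_n=|B|$. The ball with the same volume as $\Omega$ is $\Omega^*$, and its radius is $R$. The \emph{isoperimetric ratio} is $I(\Omega)=|\partial\Omega|/|\Omega|^{(n-1)/n}$.

For a positive compact operator $\Gamma$, we write $s_k(\Gamma)$ for the sum of its $k$ largest eigenvalues and $\|\Gamma\|_r$ for its Schatten norm, so that $\|\Gamma\|_\infty$ is the operator norm. The exponent conjugate to $p$ is $p'$.
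\end{definition}

Two elementary inequalities will be needed later:
\begin{equation}\label{basic}
s_k(\Gamma)\le k^{1/p}\|\Gamma\|_{p'}\quad(1\le p<\infty),
\qquad\qquad
|\Omega|^{1/n}\ge\frac{2R}{\sqrt n}.
\end{equation}
The first is H\"older's inequality. The second holds because $\Omega^*$ contains a cube of side $2R/\sqrt n$. Facts about the spectrum of the ball are gathered in Appendix~A.

\section{An averaged variational principle and a Weyl-type bound for the Steklov problem}

The idea of \cite{Kro,HaSt} is to give up the orthogonality of trial functions. One writes down the variational inequality for each member of a large family and integrates. The unknown eigenfunctions then enter only through their overlap with the family as a whole, which can be estimated without knowing them.

To treat both problems together, let $(\mathcal H,\lambda_k)$ stand for either $(L^2(\partial\Omega),\sigma_k)$ or $(L^2(\Omega),\mu_k)$. Let $\Pi$ be the orthogonal projector in $\mathcal H$ onto the span $W$ of the eigenfunctions numbered $0,\dots,k-1$. For $u\in H^1(\Omega)$ the spectral theorem gives
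\begin{equation}\label{var}
\lambda_k\,\|u-\Pi u\|_{\mathcal H}^2\le\int_\Omega|\nabla u|^2 .
\end{equation}
(In the Steklov case, one first replaces $u$ by the harmonic function with the same trace, which does not increase the right side.)

The following is a variant of \cite[Theorem 3.1]{HaSt}. We discard the sum of the lower eigenvalues that is retained there, and we allow the trial functions to be measured in auxiliary spaces.

\begin{theorem}\label{avp}
Let $z\mapsto f_z\in H^1(\Omega)$ be square integrable on a measure space $\mathfrak M$. Let $J_i:\mathcal H\to\mathcal H_i$ be finitely many operators into Hilbert spaces, with $\sum_i\|J_iu\|^2\le\kappa\|u\|^2$ for all $u\in\mathcal H$. Set
\[
\Gamma_i=\int_{\mathfrak M}|J_if_z\rangle\langle J_if_z|\,dz .
\]
Then for each $k\ge1$,
\begin{equation}\label{avpineq}
\lambda_k\sum_i\big(\Tr\Gamma_i-s_k(\Gamma_i)\big)\le\kappa\int_{\mathfrak M}\int_\Omega|\nabla f_z|^2\,dx\,dz .
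\end{equation}
\end{theorem}

\begin{proof}
Let $\Pi_i$ be the orthogonal projector onto $J_iW$, which has rank at most $k$. Since $J_i\Pi f_z\in J_iW$,
\[
\|J_if_z\|^2-\|\Pi_iJ_if_z\|^2\le\|J_i(f_z-\Pi f_z)\|^2 .
\]
The integral of the left side is $\Tr\Gamma_i-\Tr\Pi_i\Gamma_i\ge\Tr\Gamma_i-s_k(\Gamma_i)$. Now sum over $i$ and use \eqref{var}.
\end{proof}

For the Steklov problem we must know that a trial function has enough mass on the boundary. This will come from the Gaussian isoperimetric inequality in the following form \cite{BaLe,Bob}. Let $\gamma(t)=(2\pi)^{-1/2}e^{-t^2/2}$ and $Q(t)=\int_t^\infty\gamma$.

\begin{lemma}[Bakry--Ledoux, Bobkov]\label{gauss}
Let $w$ be a probability density on $\R^n$ that is the product of $e^{-\beta|x|^2/2}$, $\beta>0$, and a log-concave function. If $A$ is a Borel set with $\int_Aw=Q(t)$, then
\[
\liminf_{\varepsilon\downarrow0}\frac1\varepsilon\int_{(A+\varepsilon B)\setminus A}w\ \ge\ \sqrt\beta\,\gamma(t).
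\]
\end{lemma}

When $w$ is continuous and $A=\Omega$, the left side is $\int_{\partial\Omega}w$.

In our first application of Theorem \ref{avp}, the average is taken over translates of a single bump function.

\begin{theorem}\label{weyl}
For every $k\ge1$,
\begin{equation}\label{weylbound}
\sigma_k(\Omega)\le\frac{720\,n}{R}\,(64k)^{\frac1{n-1}} .
\end{equation}
\end{theorem}

\begin{remarks}
1. By \eqref{ballsteklov}, $R\,\sigma_k(\Omega^*)\sim\big((n-1)!\,k/2\big)^{1/(n-1)}$ as $k\to\infty$. The exponent of $k$ in \eqref{weylbound} is therefore optimal, and so is the order of growth of the factor $n$.

2. The proof uses bumps that meet $\Omega$ in an exponentially small fraction of their mass. For these, Lemma \ref{gauss} guarantees a large boundary mass, whatever the shape of $\Omega$. The work lies in showing that many of them also have small energy.
\end{remarks}

\begin{proof}
Since $R\sigma_k$ is invariant under dilations, we may assume that $R^{n-1}=64k$. In particular $R\ge1$, and we must show that $\sigma_k\le720n$. Let
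\[
g(x)=(1-|x|^2)_+,\qquad f_y(x)=g(x-y)^{n/2},\qquad Z=\int_{\R^n}g^n .
\]
As $g\ge3/4$ on $\frac12B$, we have $\omega_n/Z\le(8/3)^n$. Define
\[
\theta(y)=\frac1Z\int_\Omega f_y^2,\qquad
E(y)=\frac1Z\int_\Omega|\nabla f_y|^2,\qquad
P(y)=\frac1Z\int_{\partial\Omega}f_y^2 .
\]
The function $\theta$ is continuous and compactly supported, with $0\le\theta\le1$ and $\int\theta=|\Omega|$.

We begin with three estimates. First, $|\nabla f_0|^2\le n^2g^{n-2}\mathbf 1_B$. H\"older's inequality, applied on $\Omega\cap(y+B)$ and on $B$ respectively, gives
\begin{equation}\label{energy}
E\le\frac{64}9\,n^2\,\theta^{1-2/n}\quad\text{where }\theta>0,
\qquad\qquad
\int_{\R^n}E\le\frac{64}9\,n^2|\Omega| .
\end{equation}
Second, $\theta(y)^{1/n}=Z^{-1/n}\|g(\cdot-y)\|_{L^n(\Omega)}$ and $\|\nabla g\|_{L^n(\R^n)}\le2\omega_n^{1/n}$. Hence
\begin{equation}\label{lip}
|\theta(y)^{1/n}-\theta(y')^{1/n}|\le\tfrac{16}3\,|y-y'| .
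\end{equation}
Third, we claim that
\begin{equation}\label{perim}
P(y)\ge\tfrac n2\,\theta(y)\qquad\text{whenever }0<\theta(y)\le e^{-n}.
\end{equation}
The function $g^ne^{n|x|^2}$ is log-concave, because $s\mapsto\log(1-s)+s$ is concave and nonincreasing on $[0,1)$. Thus Lemma \ref{gauss} applies to $f_y^2/Z$, after a translation, with $\beta=2n$. Write $\theta(y)=Q(t)$. Since $Q(1)>e^{-2}$, we have $t>1$. From $e^{-n}\ge Q(t)\ge\gamma(t+1)$ we obtain
\[
4t^2\ge(t+1)^2\ge2n-\log2\pi\ge n .
\]
As $\gamma(t)\ge tQ(t)$, it follows that $P\ge\sqrt{2n}\,t\,\theta\ge n\theta/\sqrt2$. This proves \eqref{perim}.

We shall average over the set
\[
\mathfrak M=\{y:\ 0<\theta(y)\le e^{-n},\ \ E(y)\le180\,n^2\theta(y)\},
\]
on which $E\le360\,nP$ by \eqref{perim}. The next step is to show that
\begin{equation}\label{many}
|\mathfrak M|\ge\frac{\omega_nR^{n-1}}{32}=2k\,\omega_n .
\end{equation}
Let $U=\{\theta>e^{-n}\}$, which is bounded and open.

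Suppose first that $|U|\ge|\Omega|/2$. On $(U+\frac1{32}B)\setminus U$, inequality \eqref{lip} gives $\theta^{1/n}\ge e^{-1}-\frac16>\frac15$. By \eqref{energy}, this set is contained in $\mathfrak M$. The Brunn--Minkowski inequality then yields
\[
|\mathfrak M|\ge\frac n{32}\,\omega_n^{1/n}|U|^{1-1/n}\ge\frac n{64}\,\omega_nR^{n-1},
\]
which implies \eqref{many}.

Suppose instead that $|U|<|\Omega|/2$. Then $\int_U\theta<|\Omega|/2$. By the second part of \eqref{energy}, the integral of $\theta$ over $\{E>180n^2\theta\}$ is at most $|\Omega|/4$. Therefore $\int_{\mathfrak M}\theta\ge|\Omega|/4$, and
\[
|\mathfrak M|\ge\tfrac14e^n|\Omega|\ge\omega_nR^n .
\]
Since $R\ge1$, \eqref{many} holds in this case too.

Finally, apply Theorem \ref{avp} to $\hat f_y=f_y/\|f_y\|_{L^2(\partial\Omega)}$, $y\in\mathfrak M$, with Lebesgue measure and with the identity as the only operator $J_i$. Then $\Tr\Gamma=|\mathfrak M|$. For $\psi\in L^2(\partial\Omega)$, the Cauchy--Schwarz inequality gives
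\[
\int_{\mathfrak M}|\langle\hat f_y,\psi\rangle|^2dy
\le\int_{\R^n}\int_{\partial\Omega\cap(y+B)}|\psi|^2\,dy=\omega_n\|\psi\|^2 .
\]
Hence $s_k(\Gamma)\le k\omega_n\le|\mathfrak M|/2$, and \eqref{avpineq} gives $\sigma_k|\mathfrak M|/2\le360\,n|\mathfrak M|$.
\end{proof}

The theorem of \cite{CEG} states that bounded smooth domains in $\R^n$ satisfy
\begin{equation}\label{ceg}
\sigma_k(\Omega)\,|\Omega|^{1/n}I(\Omega)\le C_n\,k^{2/n}.
\end{equation}
Together with Theorem \ref{weyl}, it gives the rate of growth for every normalization between \eqref{weylbound} and \eqref{ceg}.

\begin{corollary}\label{rates}
For $0\le\alpha\le1$, let $\delta(\alpha)=\frac{1-\alpha}{n-1}+\frac{2\alpha}n$. There are constants $c_n,C_n>0$ such that for all $k\ge1$,
\[
c_n\,k^{\delta(\alpha)}\le\sup_\Omega\ \sigma_k(\Omega)\,|\Omega|^{1/n}I(\Omega)^\alpha\le C_n\,k^{\delta(\alpha)},
\]
where the supremum is over bounded smooth domains in $\R^n$. In particular,
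\[
\sup_\Omega\ \sigma_k(\Omega)\,|\partial\Omega|^{\frac1{n-1}}\ \asymp\ k^{\frac{n^2-2}{n(n-1)^2}} .
\]
\end{corollary}

In $\R^3$, for instance, the optimal exponent is $1/2$ for given volume and $7/12$ for given perimeter, while \eqref{ceg} gives $2/3$ for both. Only the upper bound is claimed as new. The lower bound comes from the perforated domains of \cite{GHL,GKL}.

\begin{proof}
For the upper bound, multiply the power $1-\alpha$ of \eqref{weylbound} by the power $\alpha$ of \eqref{ceg}. The lower bound is verified in Appendix~A. The last statement is the case $\alpha=1/(n-1)$.
\end{proof}

\section{An extension of the inequalities of Brock and Weinberger to all eigenvalues}

For the first positive eigenvalue the maximizer is known \cite{Bro,Wei}.

\begin{proposition}[Brock, Weinberger]\label{bw}
$\sigma_1(\Omega)\le\sigma_1(\Omega^*)$ and $\mu_1(\Omega)\le\mu_1(\Omega^*)$.
\end{proposition}

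Bucur and Henrot \cite{BuHe} showed that $\mu_2$ is maximized by two equal balls. For general $k$, bounds of Weyl type do not suffice for a comparison with the ball that is uniform in the dimension. For example, $\sigma_n(\Omega^*)=1/R$, while the right side of \eqref{weylbound} exceeds $n/R$. The reason is that the ball has about $n^m/m!$ eigenfunctions of degree $m$ when $m\ll n$, and the Weyl asymptotics set in only when $k$ is exponentially large in $n$.

To find this many low eigenvalues in an arbitrary set, we use plane waves, as Kr\"oger did, with a Gaussian distribution of frequencies. For a bounded measurable set $A\subset\R^d$ of positive measure, averaging $e^{i\xi\cdot x}$ over the centered Gaussian of covariance $\tau\,\mathrm{Id}$ produces the operator on $L^2(A)$ with kernel
\[
\Gamma_{A,\tau}(x,y)=e^{-\tau|x-y|^2/2},\qquad\Tr\Gamma_{A,\tau}=|A| .
\]
The customary estimate $s_k(\Gamma)\le k\|\Gamma\|_\infty$ is too wasteful here. We shall instead use \eqref{basic} with $p$ of order $\log(d/m)$.

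Let $\mathcal G_d$ be the $L^2$ space of the standard Gaussian measure on $\R^d$, so that $\mathcal G_d=\mathcal G_1\otimes\mathcal G_{d-1}$. Let $\varphi_x(\xi)=e^{ix\cdot\xi}$. These are unit vectors in $\mathcal G_d$, and $\langle\varphi_x,\varphi_y\rangle=e^{-|x-y|^2/2}$. For an integrable function $w\ge0$ on $\R^d$, put
\[
\rho[w]=\int_{\R^d}w(x)\,|\varphi_x\rangle\langle\varphi_x|\,dx .
\]
The map $S:L^2(A)\to\mathcal G_d$, $Sf=\int_Af(x)\varphi_x\,dx$, satisfies $S^*S=\Gamma_{A,1}$ and $SS^*=\rho[\mathbf 1_A]$. These two operators therefore have the same nonzero eigenvalues.

We first estimate $\rho[w]$ in one dimension. Norm inequalities of this kind, for coherent states indexed by the complex plane rather than by the real line, were studied by De Palma \cite{DeP}.

\begin{lemma}\label{oned}
Let $q\ge64$, $p=\frac14\log q$, and $\Lambda=(6/\sqrt q)^{1/q}$. If $w\ge0$ belongs to $L^1(\R)\cap L^{q'}(\R)$, then $\|\rho[w]\|_{p'}\le\Lambda\|w\|_{q'}$.
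\end{lemma}

\begin{proof}
Note that $1<p\le q^{1/4}\le q/2$. Let $X\ge0$ be an operator on $\mathcal G_1$ with $\Tr X^p\le1$, and let $F(x)=\langle\varphi_x,X\varphi_x\rangle\in[0,1]$. Since $\Tr X\rho[w]=\int wF$, duality and H\"older's inequality reduce the lemma to
\begin{equation}\label{dual}
\int_\R F^q\le\frac6{\sqrt q}.
\end{equation}

For $v\in\mathcal G_1$, Plancherel's theorem gives
\[
\int_\R|\langle\varphi_x,v\rangle|^2dx=2\pi\int_\R|v|^2\gamma^2\,d\xi\le\sqrt{2\pi}\,\|v\|^2 .
\]
By Jensen's inequality $F(x)^p\le\langle\varphi_x,X^p\varphi_x\rangle$, and hence $\int F^p\le\sqrt{2\pi}$. With $\varepsilon_0=q^{-1/2}\le\frac18$, it follows that
\begin{equation}\label{low}
\int_{\{F\le1-\varepsilon_0\}}F^q\le\sqrt{2\pi}\,(1-\varepsilon_0)^{q-p}\le\sqrt{2\pi}\,e^{-\sqrt q/2}\le\frac{2\sqrt{2\pi}}{e\sqrt q}.
\end{equation}

If $F\le1-\varepsilon_0$ everywhere, we are done. Otherwise, let $\chi_1\ge\chi_2$ be the two largest eigenvalues of $X$, and let $v_1$ be a unit eigenvector for $\chi_1$. Then $1\ge\chi_1>1-\varepsilon_0$, so
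\[
\chi_2^p\le1-\chi_1^p\le p\,\varepsilon_0\le q^{-1/4}=e^{-p}.
\]
Thus $\chi_2\le1/e$. Setting $a(x)=|\langle\varphi_x,v_1\rangle|^2$, we get $F\le a+(1-a)/e$, whence $1-a\le2(1-F)$.

Suppose that $F(x),F(y)\ge1-\varepsilon$ with $\varepsilon\le\varepsilon_0$. Splitting $\varphi_x$ and $\varphi_y$ into components parallel and orthogonal to $v_1$ shows that
\[
e^{-(x-y)^2/2}=|\langle\varphi_x,\varphi_y\rangle|\ge(1-2\varepsilon)-2\varepsilon=1-4\varepsilon\ge\tfrac12 .
\]
Hence $(x-y)^2\le-2\log(1-4\varepsilon)\le16\varepsilon$, and the set $\{F\ge1-\varepsilon\}$ has measure at most $4\sqrt\varepsilon$. Since $F^q\le e^{-q(1-F)}=\int_{1-F}^\infty qe^{-q\varepsilon}d\varepsilon$,
\begin{equation}\label{high}
\int_{\{F>1-\varepsilon_0\}}F^q\le\int_0^\infty qe^{-q\varepsilon}\,4\sqrt\varepsilon\,d\varepsilon=\frac{2\sqrt\pi}{\sqrt q}.
\end{equation}
The sum of \eqref{low} and \eqref{high} gives \eqref{dual}.
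\end{proof}

The passage to higher dimensions uses an argument that King \cite{Kin} devised for entanglement-breaking channels. It rests on the Araki--Lieb--Thirring inequality \cite{LiTh,Ara}: for bounded positive operators $N,D$ and $r\ge1$,
\begin{equation}\label{alt}
\Tr\,(N^{1/2}DN^{1/2})^r\le\Tr\,N^{r/2}D^rN^{r/2}.
\end{equation}

\begin{lemma}\label{tensor}
Let $p,q,\Lambda$ be as in Lemma \ref{oned}. If $w\ge0$ is a bounded measurable function of bounded support on $\R^d$, then $\|\rho[w]\|_{p'}\le\Lambda^d\|w\|_{q'}$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=1$ being Lemma \ref{oned}. Put $r=p'$. For $t\in\R$, write the operator $\rho[w(t,\cdot)]$ on $\mathcal G_{d-1}$ as $b(t)N_t$, where
\[
b(t)=\|\rho[w(t,\cdot)]\|_r\le\Lambda^{d-1}\|w(t,\cdot)\|_{q'},\qquad N_t\ge0,\qquad\Tr N_t^r\le1 .
\]
Let $N$ act on $L^2(\R;\mathcal G_{d-1})=L^2(\R)\otimes\mathcal G_{d-1}$ as multiplication by $N_t$. Define $T:L^2(\R)\to\mathcal G_1$ by $Tf=\int\sqrt{b(t)}\,f(t)\varphi_t\,dt$. Then $TT^*=\rho[b]$, and
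\[
\rho[w]=\int_\R b(t)\,|\varphi_t\rangle\langle\varphi_t|\otimes N_t\,dt=(T\otimes1)\,N\,(T^*\otimes1).
\]
This operator has the same nonzero eigenvalues as $N^{1/2}(T^*T\otimes1)N^{1/2}$. Write $T^*T=\sum_jt_j|h_j\rangle\langle h_j|$ with $h_j$ orthonormal in $L^2(\R)$. By \eqref{alt},
\[
\Tr\rho[w]^r\le\sum_jt_j^r\int_\R|h_j(t)|^2\,\Tr N_t^r\,dt\le\sum_jt_j^r=\Tr\rho[b]^r .
\]
Lemma \ref{oned} now gives $\|\rho[w]\|_r\le\Lambda\|b\|_{q'}\le\Lambda^d\|w\|_{q'}$.
\end{proof}

We can now bound the sum of eigenvalues that appears in Theorem \ref{avp}.

\begin{proposition}\label{kyfan}
Let $d,m,k$ be positive integers with $k\le2\binom{d+m}m$. If
\begin{equation}\label{hyp}
\tau\,|A|^{2/d}\ge4\cdot10^8\,\frac{m(d+m)}{d^2},
\end{equation}
then $s_k(\Gamma_{A,\tau})\le|A|/2$.
\end{proposition}

\begin{proof}
By scaling we may take $\tau=1$. Let $\ell=|A|^{1/d}$ and $\Gamma=\Gamma_{A,1}$.

Suppose first that $m>d/64$. Then $m\ge(d+m)/65$, so \eqref{hyp} gives $\ell\ge2400\,(1+m/d)$. Moreover $k\le\big(2e(1+m/d)\big)^d$, and $\|\Gamma\|_\infty\le(2\pi)^{d/2}$ by Young's inequality. Hence
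\[
\frac{s_k(\Gamma)}{|A|}\le\left(\frac{2e\sqrt{2\pi}\,(1+m/d)}{\ell}\right)^d\le\frac12 .
\]

Suppose next that $m\le d/64$, and take $q=d/m$ and $p=\frac14\log q$. Then
\[
k\le\big(2e(q+1)\big)^m\le(6q)^m\le q^{3m/2},
\]
so $k^{1/p}\le e^{6m}$. Also $\ell\sqrt q\ge2\cdot10^4$ by \eqref{hyp}. From \eqref{basic} and Lemma \ref{tensor} with $w=\mathbf 1_A$,
\[
\frac{s_k(\Gamma)}{|A|}\le k^{1/p}\Lambda^d|A|^{-1/q}\le\left(\frac{6e^6}{\ell\sqrt q}\right)^m\le\frac12 .
\qedhere
\]
\end{proof}

Proposition \ref{bw} extends to the whole spectrum as follows.

\begin{theorem}\label{main}
For every $n\ge2$, every bounded Lipschitz open set $\Omega\subset\R^n$, and every $k\ge1$,
\[
\sigma_k(\Omega)\le2\cdot10^{10}\,\sigma_k(\Omega^*),
\qquad\qquad
\mu_k(\Omega)\le2\cdot10^{8}\,\mu_k(\Omega^*).
\]
\end{theorem}

\begin{remarks}
1. Since the ball is itself a competitor, the theorem determines $\sup\sigma_k$ and $\sup\mu_k$ at given volume up to absolute factors. We have made no attempt to reduce these factors.

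2. Kr\"oger's bound for $\mu_k$ is of order $n^2k^{2/n}/R^2$. So is the bound conjectured by P\'olya, which is the object of recent work such as \cite{HJLW}. On the other hand, $\mu_k(\Omega^*)\le(n+2)/R^2$ for $k\le n$, as the coordinate functions show. In that range Theorem \ref{main} improves on both bounds by a factor of order $n$.

3. The number of Steklov eigenvalues below $\beta>0$ equals the number of negative eigenvalues of the Robin form $\int_\Omega|\nabla u|^2-\beta\int_{\partial\Omega}|u|^2$. This number is therefore at least as large for $\Omega$ with parameter $2\cdot10^{10}\beta$ as for $\Omega^*$ with parameter $\beta$.
\end{remarks}

\begin{proof}
Let $\ell=|\Omega|^{1/n}$, so that $n\ell^2\ge4R^2$ by \eqref{basic}. We apply Theorem \ref{avp} to $f_\xi(x)=e^{i\xi\cdot x}$, where $\xi\in\R^n$ is a centered Gaussian vector of covariance $\tau\,\mathrm{Id}$. The double integral in \eqref{avpineq} then equals $n\tau|\Omega|$.

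We begin with the Neumann problem. Choose $m\ge1$ with $\binom{n+m-1}n\le k<\binom{n+m}n$, and let
\[
\tau=4\cdot10^8\,\frac{m(n+m)}{n^2\ell^2}.
\]
With the identity as the only operator $J_i$, we have $\Gamma=\Gamma_{\Omega,\tau}$. Proposition \ref{kyfan} with $d=n$, together with \eqref{ballneumann}, gives
\[
\mu_k(\Omega)\le2n\tau\le2\cdot10^8\,\frac{m(n+m)}{R^2}\le2\cdot10^8\,\mu_k(\Omega^*).
\]

For the Steklov problem let $d=n-1$, and define $m\ge1$ by $\sigma_k(\Omega^*)=m/R$. By \eqref{ballsteklov}, $k<2\binom{d+m}m$. If $m\ge d$, then $k\le(4em/d)^d$, and Theorem \ref{weyl} already gives
\[
R\,\sigma_k(\Omega)\le720\,n\cdot64\cdot\frac{4em}d\le2\cdot10^6\,m .
\]
We may therefore assume that $m<d$.

The boundary measure may be very unevenly distributed, so we measure the trial functions on the shadows of $\Omega$ instead. Let $A_i\subset\mathbf e_i^\perp\cong\R^d$ be the projection of $\Omega$ along the coordinate vector $\mathbf e_i$. For $y\in A_i$, let
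\[
h_i(y)=\sup\{t:\ y+t\mathbf e_i\in\Omega\},
\qquad
(J_iu)(y)=u\big(y+h_i(y)\mathbf e_i\big).
\]
The function $h_i$ is lower semicontinuous, and its graph lies in $\partial\Omega$. If $\nu$ is the unit normal, the area formula gives $\int_{A_i}|J_iu|^2\le\int_{\partial\Omega}|u|^2|\nu_i|$. Thus $J_i$ maps $L^2(\partial\Omega)$ into $L^2(A_i)$. Since $\sum_i|\nu_i|\le\sqrt n$, we may take $\kappa=\sqrt n$ in Theorem \ref{avp}.

Writing $\xi=\xi'+\xi_i\mathbf e_i$, we have $J_if_\xi(y)=e^{i\xi_ih_i(y)}e^{i\xi'\cdot y}$. The components $\xi'$ and $\xi_i$ are independent. Hence $\Gamma_i$ is an average, over $\xi_i$, of operators unitarily equivalent to $\Gamma_{A_i,\tau}$. Because $s_k$ is convex and unitarily invariant,
\begin{equation}\label{shadow}
\Tr\Gamma_i=|A_i|,\qquad s_k(\Gamma_i)\le s_k(\Gamma_{A_i,\tau}).
\end{equation}

The Loomis--Whitney inequality \cite{LoWh} states that $\prod_i|A_i|\ge|\Omega|^{n-1}$, and so $\sum_i|A_i|\ge n\ell^d$. Let $\mathcal I$ be the set of indices with $|A_i|\ge\ell^d/2$. Then
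\[
\sum_{i\in\mathcal I}|A_i|\ge\frac n2\,\ell^d,
\qquad\text{and}\qquad
|A_i|^{1/d}\ge\frac\ell2\quad(i\in\mathcal I).
\]
Choose $\tau=64\cdot10^8\,m/(n\ell^2)$. As $m(d+m)/d^2\le2m/d\le4m/n$, condition \eqref{hyp} holds for every $A_i$ with $i\in\mathcal I$. Using only these indices in \eqref{avpineq}, we conclude from \eqref{shadow} and Proposition \ref{kyfan} that
\[
\sigma_k(\Omega)\cdot\frac n4\,\ell^d\le\sqrt n\cdot n\tau\ell^n .
\]
That is,
\[
\sigma_k(\Omega)\le4\sqrt n\,\tau\ell=256\cdot10^8\,\frac m{\sqrt n\,\ell}\le128\cdot10^8\,\frac mR .
\qedhere
\]
\end{proof}

The following examples indicate the limits of Theorem \ref{main}.

\begin{examples}
1. The factors cannot be replaced by $1$. If $\Omega$ consists of two equal balls with disjoint closures, then $\sigma_2(\Omega)=2^{1/n}\sigma_2(\Omega^*)$ and $\mu_2(\Omega)=2^{2/n}\mu_2(\Omega^*)$.

2. No reverse inequality holds. A set with $k+1$ components has $\sigma_k=\mu_k=0$.
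\end{examples}

\appendix
\section{Spectral analysis of the ball}

The Steklov eigenfunctions of $\Omega^*$ are the homogeneous harmonic polynomials, and those of degree $m$ have eigenvalue $m/R$. With $d=n-1$, the harmonic polynomials of degree at most $m$ form a space of dimension $D_m=\binom{d+m}d+\binom{d+m-1}d$. Thus
\begin{equation}\label{ballsteklov}
\sigma_k(\Omega^*)=\frac mR\quad\text{for }D_{m-1}\le k<D_m,
\qquad\qquad
D_m\le2\binom{d+m}m .
\end{equation}

For the Neumann eigenvalues a lower bound suffices:
\begin{equation}\label{ballneumann}
\mu_k(\Omega^*)\ge\frac{m(m+n)}{R^2}\qquad\text{for }k\ge\binom{n+m-1}n .
\end{equation}
To see this, take $R=1$ and compare the Dirichlet integral with the smaller form $\int_B\big(|\nabla u|^2-|x\cdot\nabla u|^2\big)$. On polynomials, this form is represented in $L^2(B)$ by the classical operator
\[
-\Delta+(x\cdot\nabla)^2+n\,x\cdot\nabla .
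\]
The operator is symmetric and does not raise the degree. It multiplies the leading part of a polynomial of degree $j$ by $j(j+n)$. Its eigenspaces are therefore the spaces of orthogonal polynomials of degree $j$, with eigenvalues $j(j+n)$. Polynomials are dense in $H^1(B)$, so $\int_B|\nabla u|^2\ge m(m+n)\int_B|u|^2$ whenever $u$ is orthogonal to the polynomials of degree less than $m$. These span a space of dimension $\binom{n+m-1}n$, and \eqref{ballneumann} follows.

It remains to verify the lower bound in Corollary \ref{rates}. For $b>0$, let $\Sigma_k(b)$ be the min-max values on $H^1(B)$ of
\[
\frac{\int_B|\nabla u|^2}{\int_{\partial B}|u|^2+b\int_B|u|^2}.
\]
By the homogenization theorem of Girouard, Henrot and Lagac\'e \cite{GHL}, there are smooth domains $\Omega_\varepsilon$, obtained by removing small periodically placed balls from $B$, such that as $\varepsilon\to0$,
\[
|\Omega_\varepsilon|\to|B|,\qquad
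|\partial\Omega_\varepsilon|\to|\partial B|+b|B|,\qquad
\sigma_k(\Omega_\varepsilon)\to\Sigma_k(b)\quad\text{for each }k .
\]
Let $k\ge2$, $j=\lfloor k/2\rfloor$, and $b=\mu_j(B)/\sigma_j(B)$. Suppose that $u$ is orthogonal in $L^2(\partial B)$ to the first $j$ Steklov eigenfunctions, and in $L^2(B)$ to the first $j$ Neumann eigenfunctions. By \eqref{var}, the denominator above is then at most $2\sigma_j(B)^{-1}\int_B|\nabla u|^2$. Hence $\Sigma_k(b)\ge\sigma_j(B)/2$.

The supremum in Corollary \ref{rates} is therefore at least
\[
c_n\,\sigma_j(B)\,b^\alpha=c_n\,\sigma_j(B)^{1-\alpha}\mu_j(B)^\alpha .
\]
By \eqref{ballsteklov} and \eqref{ballneumann}, this is at least $c_n'k^{\delta(\alpha)}$. For $k=1$ the ball itself suffices.

\end{document}
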